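\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\acr}{\alpha_{cr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}
\newcommand{\ms}[1]{\langle #1\rangle}

\begin{document}

\title{Sharp space-time estimates for the Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mixed-norm conjecture of Lee, Rogers and Seeger for the Schr\"odinger equation in one dimension, and disprove it in all higher dimensions. We also find the optimal Besov index in their equivalence between space-time estimates and adjoint restriction.
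\end{abstract}

\maketitle

\section{Introduction}

Let $Uf(x,t)=e^{it\Delta}f(x)$ be the solution of $i\partial_tu+\Delta u=0$ on $\R^d\times I$ with initial value $f$, where $I=[-1,1]$. Lee, Rogers and Seeger \cite{LRS} studied the inequality
\begin{equation}\label{main}
\|Uf\|_{L^q(\R^d;L^r(I))}\le C\|f\|_{L^p_\alpha(\R^d)},\qquad p,q,r\ge2,
\end{equation}
in which the time norm is taken first. They also considered data in the Besov spaces $B^p_{\alpha,\nu}$, normed by $(\sum_{k\ge0}2^{k\alpha\nu}\|P_kf\|_p^\nu)^{1/\nu}$, where the $P_k$ are the Littlewood--Paley projections. Recall that $B^p_{\alpha,2}\subset L^p_\alpha\subset B^p_{\alpha,p}$ for $2\le p<\infty$. The critical regularity is
$$\acr(p;q,r)=d\big(1-\tfrac1p-\tfrac1q\big)-\tfrac2r .$$

\begin{conjecture}[{\cite[Conjecture 1.6]{LRS}}]
Let $2\le p<\infty$ and $2\le r\le\infty$, with $\frac dp+\frac1r<\frac d2$ and $\frac{2d+1}p+\frac1r<d$. Then $U:B^p_{\alpha,p}(\R^d)\to L^p(\R^d;L^r(I))$ is bounded for $\alpha=\acr(p;p,r)$.
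\end{conjecture}

We show that this is true if and only if $d=1$. We begin with the case $q=r$ of \eqref{main}, which is governed by Fourier restriction.

\subsection*{\it Connection with adjoint restriction estimates}
Let
$$Eg(x,t)=\int e^{i(x\cdot y-t|y|^2/2)}g(y)\,dy,$$
and write $\mathrm R^*(p\to q)$ for the estimate $\|Eg\|_{L^q(\R^{d+1})}\lc\|g\|_p$, with $g$ supported in the unit ball. By \cite[Theorem 1.1]{LRS}, for $2\le p\le q<\infty$ and $\nu\le2$ this is equivalent to the critical $B^p_{\alpha,\nu}\to L^q$ bound for $U$. The authors asked whether $\nu\le2$ is needed and whether Sobolev data are allowed. Both questions have the following answer.

\begin{theorem}\label{index}
Let $2\le p\le q<\infty$, $0<\nu\le\infty$ and $\alpha=\acr(p;q,q)$. The following are equivalent:

(i) $\mathrm R^*(p\to q)$ holds and $\nu\le q$.

(ii) $U:B^p_{\alpha,\nu}(\R^d)\to L^q(\R^d\times I)$ is bounded.

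\noindent In particular, $U:L^p_\alpha\to L^q(\R^d\times I)$ is bounded if and only if $\mathrm R^*(p\to q)$ holds.
\end{theorem}

The short proof uses the restriction theorem
\begin{equation}\label{R}
\mathrm R^*(q\to q)\text{ holds for all }q>\tfrac{2(d+1)}d .
\end{equation}
This is classical for $d=1$ (see \cite{Z}) and is proved for $d\ge2$ in the recent preprints \cite{O1,O2}. Our other results do not depend on these preprints.

For $r>q$ the conjecture goes below the exponent $2(d+1)/d$, where \eqref{R} gives no critical estimates. We need instead an extension estimate relative to a measure. Call a measure $\mu$ on $\R^2$ {\it one-dimensional} if $\mu(Q)\le\rho$ for every dyadic square $Q$ of side $\rho\ge1$. Most of the paper is devoted to the following result.

\begin{theorem}\label{weighted}
Let $d=1$ and $q>3$. Then $\|Eg\|_{L^q(\mu)}\le C_q\|g\|_3$ for all one-dimensional measures $\mu$ and all $g$ supported in $[0,1]$.
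\end{theorem}

The estimate fails for $q<3$: take $g=\chi_{[0,\eps]}$ and length measure on the $t$-axis.

\subsection*{\it Necessary conditions}
By \cite[Proposition 1.3]{LRS}, \eqref{main} requires $p\le q$ and
\begin{equation}\label{nec}
\alpha\ge\alpha_*:=\max\big\{\acr(p;q,r),\ \tfrac1q-\tfrac1r,\ \tfrac1q-\tfrac1p\big\}.
\end{equation}
In higher dimensions there is a further obstruction. It comes from Bourgain's example \cite{B}, in a form close to that of Luc\`a and Rogers \cite{LR}, started at a time when the wave is spread out.

\begin{proposition}\label{counter}
Let $d\ge2$ and $2\le p\le4$. If \eqref{main} holds, with $L^p_\alpha$ or with any $B^p_{\alpha,\nu}$ on the right, then
$$\alpha\ge\frac dq-\frac{d-1}p-\frac2r+\frac{d-1}{2(d+1)} .$$
\end{proposition}

\subsection*{\it Results for $d=1$}
On the line, the conditions \eqref{nec} are sufficient, up to endpoints, for all $p,q,r$.

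\begin{theorem}\label{line}
Let $d=1$, $2\le p\le q<\infty$ and $2\le r\le\infty$.

(i) The estimate \eqref{main} holds for every $\alpha>\alpha_*$.

(ii) If $p>2$ and $\alpha=\acr(p;q,r)>\max\{\frac1q-\frac1r,\frac1q-\frac1p\}$, then $U:B^p_{\alpha,q}(\R)\to L^q(\R;L^r(I))$ is bounded.
\end{theorem}

\begin{corollary}\label{cor}
The conjecture holds for $d=1$. In particular,
\begin{equation}\label{max}
\Big\|\sup_{t\in I}|e^{it\Delta}f|\Big\|_{L^p(\R)}\lc\|f\|_{B^p_{1-2/p,p}(\R)},\qquad 3<p<\infty .
\end{equation}
For $d\ge2$ it fails whenever $r>\frac{2(d+1)}{d-1}$ and $\frac{2d+1}{d-1/r}<p<\frac{2(d+1)(2d+1)}{2d^2+d+1}$.
\end{corollary}

The case $r\le q$ of Theorem \ref{line} is in \cite{LRS}. The estimate \eqref{max} is false for $p<3$, by \eqref{nec}. It was proved for $p>4$ by Rogers and Seeger \cite{RS} and for $p>18/5$ by Wu \cite{Wu}. Zhao and Zhao \cite{ZZ} recently lowered the exponent in Wu's underlying weighted estimate from $2/9$ to $13/62$, which corresponds to $p>31/9$.

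We follow Wu in using the two-ends Furstenberg estimate of Wang and Wu \cite{WW1}, but we do not use decoupling. Instead we prove two estimates together. One is an $L^2$ bound for measures satisfying a parabolically invariant condition on tubes. (Rectangular conditions also occur in incidence geometry; see \cite{DO}.) The other is an $L^3$ bound for what remains of $Eg$ after removing any frequency set of small $\frac13$-dimensional content. This is a variant of the broad norms of \cite{BG,G}. We follow the local $L^2$ mass through the scales of the branching function of the level set, in the spirit of \cite{OS}, using the Furstenberg set theorem of Ren and Wang \cite{RW}.

We do not treat the remaining cases with $\alpha=\alpha_*$ for $d=1$, and we do not find the correct replacement for the conjecture when $d\ge2$. For $d=2$ and $r=\infty$, the threshold for $p$ lies between $30/11$ and $3$. See \cite{Lin} for other recent results in higher dimensions.

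\medskip

{\it Organization of this paper.} Theorem \ref{index} is proved in \S\ref{s:index} and Proposition \ref{counter} in \S\ref{s:counter}. After preparations in \S\ref{s:prep}, we prove Theorem \ref{weighted} in \S\ref{s:weighted}. Theorem \ref{line} and Corollary \ref{cor} are deduced in \S\ref{s:line}.

\medskip

{\it Notation.} We write $A\lc B$ for $A\le CB$, and $\|\mu\|$ for the total mass of $\mu$. For an interval $J$ we put $g_J=g\chi_J$.

\section{Proof of Theorem \ref{index}}\label{s:index}

Assume (ii). Then $\mathrm R^*(p\to q)$ holds by \cite[Theorem 1.1]{LRS}. The focusing example in \cite[\S3.2]{LRS} gives $f_k$ with frequencies of size $2^k$, $2^{k\alpha}\|f_k\|_p=1$ and $\|Uf_k\|_q\gc1$. Adding $N$ of these, with widely separated $k$ and translated far apart, gives $N^{1/q}\lc N^{1/\nu}$. Thus $\nu\le q$. (For $p=q$ this is also noted in \cite{Lin}.)

Assume (i); we may take $\nu=q$. By \eqref{R}, \cite[Proposition 5.2]{LRS} and the standard examples, $\mathrm R^*(p\to q)$ holds exactly when $q>2(d+1)/d$ and $\acr(p;q,q)\ge0$. If $p=q$, then (ii) is \cite[Corollary 1.2]{LRS}, applied with $p_0=q_0$ slightly less than $q$.

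Let $p<q$, $u_k=UP_kf$ and $c_k=2^{k\alpha}\|P_kf\|_p$. We know that $\|u_k\|_q\lc c_k$, and we claim that for some $\eps>0$
\begin{equation}\label{gain}
\|u_ju_k\|_{q/2}\lc2^{-\eps(k-j)}c_jc_k,\qquad1\le j\le k .
\end{equation}
If $\alpha>0$, let $1/q_\pm=1/q\pm\delta$ with $\delta$ small. Then $\mathrm R^*(p\to q_\pm)$ hold, and
$$\|u_j\|_{q_-}\|u_k\|_{q_+}\lc2^{-(d+2)\delta(k-j)}c_jc_k .$$

If $\alpha=0$, then $\|u_ju_k\|_{q/2}\lc c_jc_k$ holds along the whole line $q=\frac{d+2}dp'$, $2\le p<q$. By bilinear interpolation it suffices to prove \eqref{gain} for $p=2$, $q=2(d+2)/d$. After a finite decomposition into cones and a rotation, we may assume that $|\xi_1|\ge|\xi|/2$ on both frequency supports. There the paraboloid is a graph over the variables dual to $(x',t)$, with nonvanishing curvature. The Strichartz estimates \cite{KT} with $x_1$ as the evolution variable, and scaling, give
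$$\|u_k\|_{L^a_{x_1}L^b_{x',t}}\lc2^{k(1/a-1/b)}\|P_kf\|_2,\qquad\tfrac2a+\tfrac db=\tfrac d2,$$
for $(a,b)$ near $(q,q)$. H\"older's inequality, with two such pairs placed symmetrically about $(1/q,1/q)$, proves \eqref{gain}.

Now fix an integer $N\ge q$. By H\"older's inequality, with \eqref{gain} applied to the smallest and largest indices,
$$\Big\|\sum_{k\ge1}u_k\Big\|_q^q\le\sum_{k_1,\dots,k_N}\int\prod_i|u_{k_i}|^{q/N}\lc\sum_{k_1,\dots,k_N}2^{-\eps'(\max k_i-\min k_i)}\sum_ic_{k_i}^q\lc\sum_kc_k^q .$$
This proves (ii). The last assertion follows from $B^p_{\alpha,2}\subset L^p_\alpha\subset B^p_{\alpha,q}$. \qed

\section{Proof of Proposition \ref{counter}}\label{s:counter}

Let $L$ be a large integer, $R=C_0L^{2(d+1)}$ with $C_0$ a large constant, and
$$G(x,t)=\sum_{n=1}^Le^{i(nx/L-tn^2/L^2)} .$$
The mean value of $|G|^4$ over a period in both variables is at most $2L^2$. Choose $t_0$ so that the mean of $|G(\cdot,-t_0)|^4$ is at most $2L^2$. Take $\phi$ with $\phi(0)=1$ and $\widehat\phi\in C_c^\infty(-1,1)$, put $v_j=L^{-j}/2$, and let
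$$f(x)=e^{ix_1}\phi(x_1/R^{1/2})\prod_{j=2}^de^{iv_jx_j}\phi(x_j/R)\,G(x_j,-t_0).$$
Its frequencies have size about $1$, and $\|f\|_p\lc R^{(d-1/2)/p}L^{(d-1)/2}$ for $p\le4$.

Let $c>0$ be small and $|x|,|t|\le cR$. The evolution of the first factor has modulus $\gc1$ if $|x_1-2t|\le cR^{1/2}$. That of the $j$th factor has modulus $|G(x_j-2tv_j,t-t_0)|+O(cL)$. Put $t_k=t_0+2\pi L^2k$. Then $|Uf(x,t)|\gc L^{d-1}$ if in addition
$$|t-t_k|\le c,\quad|x_1-2t_k|\le\tfrac c2R^{1/2},\quad\operatorname{dist}(x_j-2t_kv_j,2\pi L\mathbb Z)\le c\quad(2\le j\le d).$$
For each $x_1$ the second condition holds for $L^{d-1}$ consecutive $k$. The corresponding points $(2t_kv_j)_{j\ge2}$ are $2\pi$-separated modulo $2\pi L$. Indeed, if $k-k'=L^im$ with $L\nmid m$ and $0\le i\le d-2$, then the coordinates with $j=i+2$ differ by $2\pi m$.

So the conditions can be met for a positive proportion of the $x$ with $|x|\le cR$, and $\|Uf\|_{L^q(\R^d;L^r[-R,R])}\gc R^{d/q}L^{d-1}$. Testing \eqref{main} on $f(\lambda\,\cdot)$ with $\lambda=R^{1/2}$ gives
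$$\lambda^{d/q-(d-1)/p-2/r}L^{(d-1)/2}\lc\lambda^\alpha .$$
Since $L$ is comparable to $\lambda^{1/(d+1)}$, the proposition follows. \qed

\section{Incidence estimates and localization}\label{s:prep}

From now on $d=1$ and $g$ is supported in $[0,1]$. In this section and the next, $R\to\infty$ along a sequence of powers of two. All other objects may depend on $R$, and we pass to subsequences without comment. We write $A\lap B$ for $A\le R^{o(1)}B$.

An {\it arc} is a dyadic subinterval of $[0,1)$, and $c_\tau$ is the left endpoint of the arc $\tau$. Squares are dyadic unless otherwise stated; $Q$ has side $\rho_Q$ and centre $z_Q=(x_Q,t_Q)$. For powers of two $1\le w\le\ell$, a {\it $(w,\ell)$-tube of slope $v$} is a set
$$\{(x,t):|t-t_0|\le\ell,\ |x-x_0-v(t-t_0)|\le w\}.$$
A measure is {\it admissible} if $\mu(T)\le(w\ell)^{1/2}$ for all such tubes with $v\in[-1,2]$. Admissible measures are one-dimensional.

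If $|\tau|=1/K$, a {\it $\tau$-tube} is a $(w,\ell)$-tube with slope in the concentric interval $5\tau$ and $K\le w\le\ell/K$. The map
$$\Phi_\tau(x,t)=\big((x-c_\tau t)/K,\ t/K^2\big)$$
takes these to the tubes with slopes in $[-2,3]$, and divides $w\ell$ by $K^3$. Also $|Eg_\tau|=K^{-1}|E\tilde g|\circ\Phi_\tau$, where $\tilde g(y)=g_\tau(c_\tau+y/K)$.

\subsection{\it Incidences}
Identify the line $x=x_0+vt$ with the point $(x_0,v)$. In the next two theorems, $\cP$ is a nonempty family of squares of small side $\kappa$ in $[0,1]^2$. Each of them is met by a set of $M$ lines with bounded, $\kappa$-separated slopes, and $\mathcal N$ is the $\kappa$-covering number of the set of all these lines. Put
$$H(a)=\min\{a,\ \tfrac a2+\tfrac16,\ 1\}.$$

\begin{theorem}[{Ren--Wang \cite[Theorem 4.1]{RW}}]\label{RW}
Given $0<a\le2$ and $\eps>0$, there is $\gamma>0$ with the following property. Suppose that each square $Q$ with $\rho_Q\ge\kappa$ contains at most $\kappa^{-\gamma}\rho_Q^a\#\cP$ members of $\cP$. Suppose also that each set of $M$ lines has at most $\kappa^{-\gamma}|J|^{1/3}M$ slopes in any interval $J$ with $|J|\ge\kappa$. Then $\mathcal N\gc\kappa^{\eps-H(a)}M$.
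\end{theorem}

The second theorem is \cite[Theorem 2.1]{WW1}, for Katz--Tao families as in \cite{WW2}, in the dual form stated in \cite[\S2.2]{Wu}.

\begin{theorem}[Wang--Wu]\label{WW}
Let $0<\eps_2<\eps_1<1$ and $\eps>0$. Suppose that each square $Q$ contains at most $\rho_Q/\kappa$ members of $\cP$. Suppose also that each set of $M$ lines has at most $\kappa^{\eps_2}M$ slopes in any interval of length $\kappa^{\eps_1}$. Then $\mathcal N\gc\kappa^{\eps+\eps_1/2}\kappa^{1/2}M^{3/2}\#\cP$.
\end{theorem}

We shall verify the hypotheses with two forms of Frostman's lemma.

\begin{lemma}\label{select}
Let $\mu$ be a measure on a square $S$ with $\mu(Q)\le\Gamma\rho_Q$ whenever $w\le\rho_Q\le\rho_S$. Then there are at least $\|\mu\|/(\Gamma w)$ squares of side $w$ and positive measure, of which at most $\rho_Q/w$ lie in any square $Q$.
\end{lemma}

\begin{proof}
Take a maximal family with the last property. Every square of side $w$ and positive measure lies in some $Q\subset S$ containing exactly $\rho_Q/w$ members. Sum $\mu(Q)\le\Gamma\rho_Q$ over the maximal such $Q$.
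\end{proof}

\begin{lemma}\label{frost}
Let $a_\tau\ge0$ be indexed by the arcs of length $1/K\ge1/R$, and let $\eta=R^{-o(1)}$. Suppose that $\sum_{\tau\not\subset V}a_\tau\ge A>0$ whenever $V$ is a union of arcs $J$ with $|J|\ge1/K$ and $\sum|J|^{1/3}\le\eta$. Then there are a power of two $M$ and a set $D$ of $M$ arcs such that $a_\tau\gap A/M$ on $D$ and
\begin{equation}\label{third}
\#\{\tau\in D:\tau\subset J\}\lap|J|^{1/3}M\quad\text{for all arcs }J .
\end{equation}
\end{lemma}

\begin{proof}
Start with $b_\tau=a_\tau$ and go through the arcs $J$ from short to long. If the total weight in $J$ exceeds $A\eta^{-1}|J|^{1/3}$, scale it down to this value. Let $V$ be the union of the maximal arcs at which this happens. At the end,
$$\sum_\tau b_\tau=A\eta^{-1}\sum_{J\text{ maximal}}|J|^{1/3}+\sum_{\tau\not\subset V}a_\tau\ge A .$$
Scale so that $\sum b_\tau=A$, discard the $b_\tau<A/2K$, and pigeonhole the dyadic size of the rest.
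\end{proof}

The next lemma converts $M$ directions at each point into a gain of $M^{-1/2}$ on tubes.

\begin{lemma}\label{thin}
Let $K\ge2$ and $K^2\le\rho\le R$, and fix a small $\delta>0$. Let $\mu$ be a finite measure, and let a set $D(z)$ of $M$ arcs of length $1/K$ be assigned measurably to each point. Assume one of the following:

(a) $\mu(Q)\le\Gamma\rho_Q$ for $K\le\rho_Q\le\rho$, and for some fixed $\delta'>0$ each interval of length $R^{-\delta}$ meets at most $R^{-\delta'}M$ arcs of $D(z)$.

(b) $\mu$ is admissible, and $\Gamma=1$.

\noindent Then there are sets $Y_\tau\subset\{z:\tau\in D(z)\}$ such that, for all $\tau$-tubes $T$ with $\ell\le\rho$,
$$\mu(Y_\tau\cap T)\le R^{C\delta}\,\Gamma M^{-1/2}(w\ell)^{1/2},\qquad\text{and}\qquad\sum_\tau\mu(Y_\tau)\ge R^{-C\delta}M\|\mu\| .$$
Here $C$ is an absolute constant.
\end{lemma}

\begin{proof}
(a) Let $\Lambda=R^{3\delta}\Gamma M^{-1/2}$. Start with $Y_\tau=\{z:\tau\in D(z)\}$. As long as some $\tau$-tube with $\ell\le\rho$ has $\mu(Y_\tau\cap T)>\Lambda(w\ell)^{1/2}$, record it and remove its points from $Y_\tau$. We show that at the end $\sum\mu(Y_\tau)\ge M\|\mu\|/2$.

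If not, there are one size $(w,\ell)$ and a set $Z$ with $\mu(Z)\gap\|\mu\|$ such that each $z\in Z$ was removed, for $\gap M$ arcs, by a tube of that size. The number $\mathcal N_0$ of recorded tubes of that size satisfies
$$\mathcal N_0\le\frac{M\|\mu\|}{\Lambda(w\ell)^{1/2}}=R^{-3\delta}\frac{M^{3/2}\|\mu\|}{\Gamma(w\ell)^{1/2}} .$$
We have $\ell/w\ge R^{2\delta}$. Otherwise $M\le K\le R^{2\delta}$ and $\mu(T)\lc\Gamma\ell\le R^{-\delta}\Lambda(w\ell)^{1/2}$, so no such tube is recorded.

In each square $S$ of side $\ell$, apply Lemma \ref{select} to $\mu|_{Z\cap S}$ and choose a point of $Z$ in each selected square. Through it draw the lines parallel to its recorded tubes. A fixed proportion of them have $1/K$-separated slopes, and $1/K\ge w/\ell$. Any interval of length $R^{-\delta}$ contains $\lc R^{-\delta'}M$ of the slopes. After scaling $S$ to unit size, Theorem \ref{WW} applies with $\kappa=w/\ell$ and $\kappa^{\eps_1}=R^{-3\delta/2+o(1)}$. Each tube meets $O(1)$ squares $S$ and contributes $O(1)$ to each covering number. Summing over $S$,
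$$\mathcal N_0\gap R^{-\delta}\Big(\frac w\ell\Big)^{1/2}M^{3/2}\frac{\mu(Z)}{\Gamma w}\gap R^{-\delta}\frac{M^{3/2}\|\mu\|}{\Gamma(w\ell)^{1/2}},$$
a contradiction.

(b) If $M\le R^{3\delta}$, take $Y_\tau=\{z:\tau\in D(z)\}$. Otherwise choose an arc $J(z)$ maximizing $|J|^{-\delta}\#\{\tau\in D(z):\tau\subset J\}$, and keep only the arcs inside it. Pigeonholing, we may assume that $|J(z)|=1/K_0$ and that exactly $M'\gc R^{-\delta}M$ arcs are kept. By maximality, an arc $J'\subset J(z)$ contains $\lc(|J'|/|J(z)|)^\delta M'$ of them. Also $K/K_0\ge M'\gc R^{2\delta}$.

For each $J$, push the restriction of $\mu$ to $\{J(z)=J\}$ forward by $\Phi_J$. By admissibility, the image satisfies (a) with $K/K_0$, $\rho/K_0^2$ and $M'$ in place of $K$, $\rho$ and $M$, with $\Gamma=K_0^{3/2}$ and $\delta'=\delta^2/2$. On pulling back, the factor $K_0^{3/2}$ is absorbed by $(w\ell)^{1/2}$.
\end{proof}

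\subsection{\it Local mass}
For any square $S$ with $\rho_S\ge1$, not necessarily dyadic, put
$$\omega_S(x)=\Big(1+\frac{|x-x_S|}{\rho_S}\Big)^{-10},\qquad\ms g_S=\int|Eg(x,t_S)|^2\omega_S(x)\,dx .$$
For dyadic $S$ define the {\it mass}
$$m(g,S)=\sum_{|\theta|=1/\rho_S}\ms{g_\theta}_S\lc\|g\|_2^2,$$
where the sum is over arcs. The reproducing formula and weighted $L^2$ orthogonality give
\begin{equation}\label{basic}
\sup_S|Eg_\theta|^2\lc\rho_S^{-1}\ms{g_\theta}_S\quad(|\theta|=1/\rho_S),\qquad\ms{g_J}_S\lc m(g_J,S)\quad(|J|\ge1/\rho_S).
\end{equation}

\begin{lemma}\label{transport}
Let $\rho_S=K\rho$ with $K\le\rho$. Consider pairs $(Q,\tau)$ with $Q\subset S$, $\rho_Q=\rho$ and $|\tau|=1/K$, and put $x(Q,\tau)=x_Q+c_\tau(t_S-t_Q)$. If $\mathcal I$ is a set of pairs in which, for each $\tau$, the points $x(Q,\tau)$ are $\rho$-separated, then $\sum_{\mathcal I}m(g_\tau,Q)\lc m(g,S)$.
\end{lemma}

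\begin{proof}
Let $\theta\subset\tau$ have length $1/\rho$. Since $|t_Q-t_S|\le K\rho\le\rho^2$, the function $Eg_\theta(\cdot,t_Q)$ is the convolution of $Eg_\theta(\cdot,t_S)$ with a kernel of size $O(\rho^{-1}(1+|x-c_\tau(t_Q-t_S)|/\rho)^{-20})$. Hence
$$\ms{g_\theta}_Q\lc\int|Eg_\theta(x,t_S)|^2\big(1+|x-x(Q,\tau)|/\rho\big)^{-10}dx .$$
The sum over $Q$ is $\lc\ms{g_\theta}_S\lc m(g_\theta,S)$. Now sum over $\theta$ and $\tau$.
\end{proof}

We also use the usual localization of the data. Multiply $Eg(\cdot,t_S)$ by a bump function at scale $\rho_S$ which equals $1$ for $|x-x_S|\le10\rho_S$. Then apply a smooth frequency cutoff which equals $1$ on $[0,1]$. This defines $Eg^S(\cdot,t_S)$ for a function $g^S$ supported in $[-1,2]$, with
\begin{equation}\label{loc}
\|g^S\|_\infty\lc\|g\|_\infty,\qquad\|g^S\|_2^2\lc\ms g_S,\qquad\sup_S|Eg-Eg^S|\lc\rho_S^{-1}\ms g_S^{1/2}.
\end{equation}
If a family of squares satisfies $\sum_S\ms g_S\lc\|g\|_2^2$ for all $g$, then interpolation gives
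\begin{equation}\label{locsum}
\sum_S\big(\|g^S\|_3^3+\ms g_S^{3/2}\big)\lc\|g\|_3^3 .
\end{equation}

\subsection{\it Rescaling}
Let $\beta_2,\beta_3,\beta_*$ be the least nonnegative numbers such that, for all $\eps>0$ and all measures $\mu$ on a square of side $\rho\ge1$,
\begin{align*}
\textstyle\int|Eg|^2d\mu&\le C_\eps\rho^{1/3+\beta_2+\eps}\|g\|_2^2&&\text{if $\mu$ is admissible,}\\
\textstyle\int|Eg|^3d\mu&\le C_\eps\rho^{\beta_3+\eps}\|g\|_3^3&&\text{if $\mu$ is admissible,}\\
\textstyle\int|Eg|^3d\mu&\le C_\eps\rho^{\beta_*+\eps}\|g\|_3^3&&\text{if $\mu$ is one-dimensional.}
\end{align*}
They are finite, since $\|\mu\|\le\rho$. We shall prove that they vanish.

\begin{lemma}\label{rescale}
Let $|\tau|=1/K$ and $K^2\le\rho\le R$. Let $\sigma$ be a measure on a square $S$ of side $\rho$, not necessarily dyadic. If $\sigma(T)\le(w\ell)^{1/2}$ for all $\tau$-tubes with $\ell\le\rho$, then
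\begin{align}
\textstyle\int|Eg_\tau|^2d\sigma&\lap K^{1/2}(\rho/K^2)^{1/3+\beta_2}\ms{g_\tau}_S,\label{res2}\\
\textstyle\int|Eg_\tau|^3d\sigma&\lap K^{-1/2}(\rho/K^2)^{\beta_3}\|g_\tau\|_3^3 .\label{res3}
\end{align}
If instead $\sigma$ is one-dimensional, then $\int|Eg_\tau|^3d\sigma\lap(\rho/K^2)^{\beta_*}\|g_\tau\|_3^3$.
\end{lemma}

\begin{proof}
The set $\Phi_\tau(S)$ is covered by a row of $O(K)$ squares $S'$ of side $\rho/K^2$, and $\sum_{S'}\ms{\tilde g}_{S'}\lc K\ms{g_\tau}_S$. Also $\|\tilde g\|_3^3=K\|g_\tau\|_3^3$. In the first case, the image of $\sigma$ on each $S'$ satisfies the tube condition for slopes in $[-2,3]$, with constant $O(K^{3/2})$. In the second case it is $O(K^2)$ times a one-dimensional measure, since the preimage of a square of side $\rho'$ is covered by $O(K)$ squares of side $K\rho'$.

On each $S'$, replace $\tilde g$ by $\tilde g^{S'}$ and split it into three pieces supported in unit intervals. By Galilean invariance, the definitions of $\beta_2,\beta_3,\beta_*$ apply to each piece. Sum over $S'$ using \eqref{loc} and \eqref{locsum}, and recall that $|Eg_\tau|=K^{-1}|E\tilde g|\circ\Phi_\tau$.
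\end{proof}

\section{Proof of Theorem \ref{weighted}}\label{s:weighted}

Let $\cV(\rho,\eta)$ consist of the unions of arcs $J$ with $|J|\ge\rho^{-1/2}$ and $\sum|J|^{1/3}\le\eta$. The empty union is allowed. Define
$$\Br_{\rho,\eta}g(z)=\min_{V\in\cV(\rho,\eta)}|E(g\chi_{V^c})(z)| .$$
This decreases as $\eta$ increases. Taking unions shows that
\begin{equation}\label{stable}
\Br_{\rho',\eta/2}(g\chi_{V^c})\ge\Br_{\rho,\eta}g\qquad\text{if }\rho'\le\rho\text{ and }V\in\cV(\rho,\eta/2).
\end{equation}

A {\it configuration} $(S,X,g,\eta,h)$ consists of a square $S$, a nonempty set $X\subset S$ with at most one point in each unit square, and $g,\eta,h$ such that $\Br_{\rho_S,\eta}g\ge h>0$ on $X$. By \eqref{basic}, $h^2\lc m(g,S)$. Put
$$\beta(\delta)=\limsup_{R\to\infty}\ \sup\ \log_R\frac{h^2(\#X)^{2/3}}{m(g,S)},\qquad\beta=\lim_{\delta\to0}\beta(\delta).$$
The supremum is over configurations with $\rho_S=R$ and $\eta=R^{-\delta}$ for which counting measure on $X$ is one-dimensional. The limit exists because $\beta(\delta)$ is nondecreasing and at most $2/3$.

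\begin{proposition}\label{narrow}
We have $\beta_2\le\max\{\beta,0\}$ and $\beta_3\le\frac32\max\{\beta,0\}$.
\end{proposition}

\begin{proposition}\label{broad}
We have $\beta\le0$.
\end{proposition}

We first deduce the theorem from these propositions.

\begin{proof}[Proof of Theorem \ref{weighted}]
The propositions give $\beta_3=0$. We claim that $\beta_*=0$. Let $\mu$ be one-dimensional on a square of side $R$, and let $\|g\|_3=1$. Let $K$ be a power of two comparable to $R^\delta$, and $M=\lceil R^{\delta^2}\rceil$. At each point, either $|Eg|\le2M\max_{|\tau|=1/K}|Eg_\tau|$, or there are $M$ arcs with $|Eg_\tau|\ge|Eg|/2K$.

By Lemma \ref{rescale}, points of the first kind contribute $\lap M^3(R/K^2)^{\beta_*}$ to $\int|Eg|^3d\mu$. Let $Y$ be the set of points of the second kind with $|Eg|\ge h$. Lemma \ref{thin}(a) applies to $\mu|_Y$ with $\delta'=\delta^2/2$, and \eqref{res3} then gives $\mu(Y)h^3\lap R^{C\delta}$. Only the levels $1/R\le h\le1$ matter. Thus
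$$\beta_*\le\max\{3\delta^2+(1-2\delta)\beta_*,\ C\delta\},$$
and letting $\delta\to0$ proves the claim.

It remains to remove the $\eps$-loss, for which we follow Tao \cite{T}. Let $\mu$ be any one-dimensional measure, $\|g\|_3=1$ and $Y=\{|Eg|>h\}$. Since $\|Eg\|_6+\|\nabla Eg\|_\infty\lc1$, the set $Y$ meets $N\lc h^{-8}$ unit squares. By the sparse covering lemma of \cite{T}, $Y$ is covered by $O_\eps(N^\eps)$ families of the following kind. A family consists of $k$ squares, not necessarily dyadic, of a common side $\rho\lc N^{C_\eps}$, whose centres are $(k\rho)^2$-separated.

Fix such a family and a smooth cutoff $\chi$ equal to $1$ on $[0,1]$. Let $T_Sg=\omega_S^{1/2}E(\chi g)(\cdot,t_S)$. Since $|E(\chi^2)(z)|\lc(1+|z|)^{-1/2}$, for $S\ne S'$ the Hilbert--Schmidt norm of $T_ST_{S'}^*$ is $\lc\rho|z_S-z_{S'}|^{-1/2}\le1/k$. By Schur's test, $\sum_S\ms g_S\lc\|g\|_2^2$.

Now $\beta_*=0$, \eqref{loc} and \eqref{locsum} give $\sum_S\int_S|Eg|^3d\mu\lc\rho^{\eps/C_\eps}\lc N^\eps$. Hence $\mu(Y)\lc h^{-3-16\eps}$. As $|Eg|\le1$, the theorem follows.
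\end{proof}

\subsection{\it Proof of Proposition \ref{narrow}}
Let $\mu$ be admissible on a square of side $R$, let $p\in\{2,3\}$, and let $\|g\|_p=1$. It suffices to estimate $h^p\mu(Y)$, where $Y=\{|Eg|\ge h\}$ and $1/R\le h\le1$. Fix $\delta>0$ and put $\eta=R^{-\delta}$.

Let $Y_1$ be the part of $Y$ where $\Br_{R,\eta}g\ge h/2$. Lemma \ref{select} gives $X\subset Y_1$ with one-dimensional counting measure and $\#X\ge\mu(Y_1)$. Since also $\mu(Y_1)\le R$,
$$h^3\mu(Y_1)\lap R^{3\beta(\delta)/2},\qquad h^2\mu(Y_1)\lap R^{1/3+\beta(\delta)} .$$

At each point of $Y\setminus Y_1$ there is $V\in\cV(R,\eta)$ with $|E(g\chi_V)|\ge h/2$. Write $V$ as a disjoint union of arcs; at most $\eta K^{1/3}$ of them have length $1/K$. By pigeonholing, there are $K\in[R^{3\delta},R^{1/2}]$, $M\le K^{1/3}$, and a set $Y_2$ with $\mu(Y_2)\gap\mu(Y\setminus Y_1)$, on which $|Eg_\tau(z)|\gap h/M$ for $M$ arcs $\tau$ of length $1/K$.

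Apply Lemma \ref{thin}(b) to $\mu|_{Y_2}$, with an arbitrarily small parameter. Then
$$M^{1-p}h^p\mu(Y_2)\lap\sum_\tau\int_{Y_\tau}|Eg_\tau|^pd\mu,$$
and Lemma \ref{rescale} applies to $\mu|_{Y_\tau}$ with a gain of $M^{-1/2}$. For $p=2$ and $p=3$ respectively we obtain
\begin{align*}
h^2\mu(Y_2)&\lap M^{1/2}K^{1/2}(R/K^2)^{1/3+\beta_2}\le R^{1/3+(1-6\delta)\beta_2},\\
h^3\mu(Y_2)&\lap M^{3/2}K^{-1/2}(R/K^2)^{\beta_3}\le R^{(1-6\delta)\beta_3}.
\end{align*}
So if $\beta_2>0$, then $\beta_2\le\beta(\delta)$, and if $\beta_3>0$, then $\beta_3\le\frac32\beta(\delta)$. Let $\delta\to0$. \qed

\subsection{\it Proof of Proposition \ref{broad}}
Suppose that $\beta>0$, so that $\beta_2\le\beta$. Choose a sequence of configurations with $\rho_S=R$, $\eta=R^{-o(1)}$, one-dimensional counting measure, and
$$m(g,S)\lap R^{-\beta}h^2(\#X)^{2/3}.$$
Pigeonhole the branching numbers of $X$ at the scales $2^{jN}$, where $N\to\infty$ slowly. This is the standard uniformization (see \cite[\S1]{WW1}), and it retains a proportion $R^{-o(1)}$ of $X$. By the Arzel\`a--Ascoli theorem, we obtain a nondecreasing $2$-Lipschitz function $n$ on $[0,1]$ such that $n(0)=0$, $n(s)\le s$, $\#X=R^{n(1)+o(1)}$, and, uniformly for dyadic $1\le R^s\le R^b\le R$,
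\begin{equation}\label{profile}
\text{each square of side $R^b$ contains $\lap R^{n(b)-n(s)}$ squares of side $R^s$ meeting $X$.}
\end{equation}
Fix this $n$, and put $e(s)=n(s)-s\le0$.

For $0<s\le1$, an {\it $s$-configuration} is any sequence of configurations satisfying \eqref{profile}, with $\rho_S=R^{s+o(1)}\le R$, $\eta=R^{-o(1)}$ and $\#X=R^{n(s)+o(1)}$. Let $F(s)$ be the largest number such that
$$m(g,S)\gap R^{F(s)}h^2$$
for all $s$-configurations. Lemma \ref{select}, the definition of $\beta$ and our choice of sequence give
\begin{equation}\label{Fbounds}
F(s)\ge\tfrac23n(s)-\beta s,\qquad F(1)\le\tfrac23n(1)-\beta .
\end{equation}
We shall contradict the second inequality.

Consider a $b$-configuration and a dyadic scale $R^{s+o(1)}$ with $0<s<b$. Among the squares of this size which meet $X$, let $\cP$ consist of those with at least half the average number of points. By \eqref{profile}, $\#\cP=R^{n(b)-n(s)+o(1)}$, and each $Q\in\cP$ contains $R^{n(s)+o(1)}$ points. Hence, for $Q\in\cP$,
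\begin{equation}\label{sub}
\Br_{\rho_Q,\eta/2}g'\ge h/2\text{ on }X\cap Q\quad\Longrightarrow\quad m(g',Q)\gap R^{F(s)}h^2 .
\end{equation}
This is uniform in $Q$ and $g'$, since we may choose the worst pair for each $R$.

The first lemma gives the growth of $F$ over short ranges of scales.

\begin{lemma}\label{short}
Let $b/2\le s<b\le1$ and $0\le a\le2$. If $n(b)-n(s')\ge a(b-s')$ for all $s'\in[s,b]$, then
$$F(b)\ge F(s)+H(a)(b-s).$$
\end{lemma}

\begin{proof}
Take a $b$-configuration and form $\cP$ with side $\rho=R^{s+o(1)}\ge\rho_S^{1/2}$. Put $K=\rho_S/\rho$. By \eqref{stable} and \eqref{sub}, Lemma \ref{frost} applies for each $Q\in\cP$, with $a_\tau=m(g_\tau,Q)$ and $A=R^{F(s)-o(1)}h^2$. We obtain a set $D(Q)$ of $M$ arcs satisfying \eqref{third}, on which $m(g_\tau,Q)\gap R^{F(s)}h^2/M$. After pigeonholing, $M$ is the same for all $Q\in\cP$.

By \eqref{profile} and the hypothesis, a square of side $R^{s'}$ contains $\lap R^{-a(b-s')}\#\cP$ members of $\cP$. Apply Theorem \ref{RW}, with $\kappa=1/K$, to the lines through $z_Q$ of slope $c_\tau$, $\tau\in D(Q)$. It gives $\gap K^{H(a)}M$ pairs $(Q,\tau)$ separated as in Lemma \ref{transport}; for $a=0$ this is trivial. Hence $m(g,S)\gap K^{H(a)}R^{F(s)}h^2$.
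\end{proof}

The second lemma crosses long ranges of scales, using the exponent $\beta_2$.

\begin{lemma}\label{long}
Let $0<s\le b/2\le1/2$. If $e(b)=\max_{[s,b]}e$, then
$$F(b)\ge\tfrac23b-\tfrac13s+\tfrac12F(s)-\beta_2(b-2s).$$
\end{lemma}

\begin{proof}
Take a $b$-configuration, put $\rho=\rho_S$, and form $\cP$ with side $K=R^{s+o(1)}\le\rho^{1/2}$. For $Q\in\cP$ and $|\tau|=1/K$, put $A_\tau(Q)=(K^{-1}\ms{g_\tau}_Q)^{1/2}$. By \eqref{basic}, $|Eg_\tau|\le C_1A_\tau(Q)$ on $Q$.

Let $V\in\cV(\rho,\eta/2)$ be a union of arcs of length at least $1/K$. We claim that
\begin{equation}\label{43}
\Sigma:=\sum_{\tau\not\subset V}A_\tau(Q)^{4/3}\gap\big(h^4R^{F(s)}/K\big)^{1/3}.
\end{equation}
Put $\lambda=(2C_1\Sigma/h)^3$. The arcs $\tau\not\subset V$ with $A_\tau(Q)>\lambda$ satisfy
$$\sum|Eg_\tau|\le C_1\Sigma\lambda^{-1/3}=h/2\quad\text{on }Q .$$
Let $g'$ be the restriction of $g$ to the other arcs outside $V$. Every set in $\cV(K,\eta/2)$ is a union of arcs of length $1/K$, so \eqref{stable} gives $\Br_{K,\eta/2}g'\ge h/2$ on $X\cap Q$. By \eqref{sub},
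$$R^{F(s)}h^2\lap m(g',Q)\le K\Sigma\lambda^{2/3}\lc K\Sigma^3h^{-2},$$
which is \eqref{43}.

Apply Lemma \ref{frost} with $a_\tau=A_\tau(Q)^{4/3}$, and pigeonhole $M$. Each remaining $Q\in\cP$ has a set $D(Q)$ of $M$ arcs satisfying \eqref{third}, on which
\begin{equation}\label{amp}
A_\tau(Q)^2\gap M^{-3/2}h^2R^{F(s)/2}K^{-1/2}.
\end{equation}

Let $\mu$ be counting measure on the centres of these squares. By \eqref{profile} and the hypothesis on $e$, there is $\Gamma=R^{e(b)-n(s)+o(1)}$ such that $\mu(Q')\le\Gamma\rho_{Q'}$ for $K\le\rho_{Q'}\le\rho$. Moreover, $\|\mu\|\gap\Gamma\rho$. By \eqref{third}, Lemma \ref{thin}(a) applies for every small $\delta$, with $\delta'=\delta/4$. So its losses are $R^{o(1)}$.

For the resulting sets $Y_\tau$ we have
$$\sum_{z_Q\in Y_\tau}A_\tau(Q)^2=\frac1K\int\Big(1+\frac{|y|}K\Big)^{-10}\int_{Y_\tau}|Eg_\tau(z+(y,0))|^2\,d\mu(z)\,dy .$$
Apply \eqref{res2} to the inner integral, with the square $S+(y,0)$. The average in $y$ of the translated weights is $\lc\omega_S$. Summing over $\tau$ and using \eqref{basic}, we get
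$$\sum_\tau\sum_{z_Q\in Y_\tau}A_\tau(Q)^2\lap\Gamma M^{-1/2}K^{1/2}(\rho/K^2)^{1/3+\beta_2}\,m(g,S).$$
The left side has $\gap M\Gamma\rho$ terms, each satisfying \eqref{amp}. The powers of $M$ and $\Gamma$ cancel, and we are left with
$$m(g,S)\gap\rho^{2/3}K^{-1/3}R^{F(s)/2}(\rho/K^2)^{-\beta_2}h^2 .\qedhere$$
\end{proof}

Combining Lemma \ref{long} with \eqref{Fbounds} and $\beta_2\le\beta$ gives
\begin{equation}\label{return}
F(b)\ge\tfrac23b+\tfrac13e(b)-\beta b+\tfrac32\beta s\qquad\text{if }0<s\le\tfrac b2\text{ and }e(s)=e(b)=\max_{[s,b]}e .
\end{equation}
Note also that $H(a)\ge\frac23a$ on $[0,1]$ and $H(a)\ge\frac13(1+a)$ on $[1,2]$. We now show that $F(1)>\frac23n(1)-\beta$. Let
$$a=\inf_{1/2\le s<1}\frac{n(1)-n(s)}{1-s}.$$

{\it Case 1: $a\le1$.} Choose $s\in[1/2,1)$ at which the quotient is at most $a+\beta$. By Lemma \ref{short} and \eqref{Fbounds},
$$F(1)\ge\tfrac23n(s)-\beta s+\tfrac23a(1-s)\ge\tfrac23n(1)-\beta s-\tfrac23\beta(1-s)>\tfrac23n(1)-\beta .$$

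In the remaining cases $a>1$, so that $e<e(1)$ on $[1/2,1)$.

{\it Case 2: $a>1$ and $e(s)\ge e(1)$ for some $s\in(0,1/2)$.} Take the largest such $s$. Then \eqref{return} applies with $b=1$. Since $e(1)\le0$,
$$F(1)>\tfrac23+\tfrac13e(1)-\beta\ge\tfrac23n(1)-\beta .$$

{\it Case 3: $e<e(1)$ on $(0,1)$.} Since $e(0)=0$ and $e\le0$, we have $e(1)=0$. Choose $\gamma$ with $\max_{[1/4,3/4]}e<\gamma<0$. Let $s$ be the last point of $[0,1/4]$, and $b$ the first point of $[3/4,1]$, at which $e=\gamma$. Then $s>0$, and \eqref{return} gives
\begin{equation}\label{Fb}
F(b)>\tfrac23b+\tfrac13\gamma-\beta b .
\end{equation}

For $0\le j\le N$ let $a_j=1+j/N$, and let $s_j$ maximize $n(s')-a_js'$ over $s'\in[b,1]$. We may take $s_0=1$ and $s_N=b$, and the $s_j$ are nonincreasing. If $s_{j+1}<s_j$, then Lemma \ref{short} applies on $[s_{j+1},s_j]$ with slope $a_j$. Also $n(s_j)-n(s_{j+1})\le a_{j+1}(s_j-s_{j+1})$. Therefore
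$$F(s_j)-F(s_{j+1})\ge\tfrac13\big(1-\tfrac1N\big)(s_j-s_{j+1})+\tfrac13\big(n(s_j)-n(s_{j+1})\big).$$
Summing and letting $N\to\infty$ gives $F(1)\ge F(b)+\frac23(1-b)-\frac13\gamma$. By \eqref{Fb},
$$F(1)>\tfrac23-\beta=\tfrac23n(1)-\beta .$$

Each case contradicts \eqref{Fbounds}, so $\beta\le0$. \qed

\section{Proof of Theorem \ref{line}}\label{s:line}

For $r\le q$ the theorem follows from \cite[Theorem 1.4 and Corollary 1.5]{LRS}, so let $r>q$. Write $\mathfrak A_\lambda(p;q,r)$ for the best constant in $\|Uf\|_{L^q(\R;L^r(I))}\le C\|f\|_p$, for $f$ with frequencies of size about $\lambda\ge1$. We first show that
\begin{equation}\label{dyadicmax}
\mathfrak A_\lambda(p;p,\infty)\lc\lambda^{1-2/p},\qquad p>3 .
\end{equation}
By \cite[Theorem 2.1]{LRS}, it suffices to prove, uniformly in $\lambda$, that
$$\int_{3\lambda\le|\xi|\le12\lambda}\ \sup_{\lambda\le s\le2\lambda}\Big|\int_{-1}^1g(y)e^{is(y^2-\xi y/\lambda)}dy\Big|^pd\xi\lc\|g\|_p^p .$$
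Linearize the supremum by a function $s(\xi)$, and let $\mu$ be the image of $d\xi$ under
$$\xi\mapsto(x,t)=\big(-s(\xi)\xi/\lambda,\,-2s(\xi)\big).$$
The left inverse $\xi=2\lambda x/t$ is uniformly Lipschitz on the region in question, so $\mu$ is a bounded multiple of a one-dimensional measure. Theorem \ref{weighted}, applied to the two halves of $[-1,1]$, gives \eqref{dyadicmax}.

In the coordinates $(1/p,1/q,1/r)$, the tetrahedron $2\le p\le q\le r\le\infty$ is cut into two polytopes by the plane $\frac1p+\frac2q+\frac1r=1$. Their common vertices are
$$(p,q,r)=(4,4,4),\quad(2,6,6),\quad(2,4,\infty),\quad(3,3,\infty).$$
The polytope on which $\alpha_*=\frac1q-\frac1r$ has the further vertices $(2,2,2)$ and $(2,2,\infty)$. The polytope $\Pi$ on which $\alpha_*=\acr$ has the further vertices $(2,\infty,\infty)$ and $(\infty,\infty,\infty)$.

We have $\mathfrak A_\lambda\lc\lambda^{\alpha_*+\eps}$ at every vertex. For $r=q$ this is \cite[Theorem 1.4]{LRS}. At $(2,4,\infty)$ it is the classical $\dot H^{1/4}\to L^4$ maximal estimate; see \cite{KPV}. This implies the bound at $(2,2,\infty)$, by localization to intervals of length $\lambda$ and H\"older's inequality. At $(3,3,\infty)$, interpolate between $(2,2,\infty)$ and \eqref{dyadicmax} with $p$ close to $3$. Interpolating within each polytope and summing over dyadic $\lambda$ proves (i).

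There is no $\eps$-loss at the vertices of $\Pi$ with $p=2$ or $p=\infty$, at $(p,p,p)$ for $p>4$, or at $(p,p,\infty)$ for $p>3$. By interpolation, $\mathfrak A_\lambda\lc\lambda^{\acr}$ in the interior of $\Pi$ and in the relative interior of its face $p=q$.

Given $(p,q,r)$ as in (ii), increase $1/p$, $1/q$ and $1/r$ by the same small amount. The resulting $(p_0,q_0,r_0)$ lies in one of these two sets, and satisfies
$$q_0<q,\qquad r_0<r,\qquad\tfrac1{p_0}-\tfrac1{q_0}=\tfrac1p-\tfrac1q .$$
By \cite[Proposition 5.1]{LRS}, the critical frequency localized bound at such a point implies the critical bound $B^p_{\alpha,q}\to L^q(\R;L^r(I))$, including the case $r=\infty$. This proves (ii). \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For $d=1$ and $p=q$, the hypotheses of the conjecture are those of Theorem \ref{line}(ii).

Let $d\ge2$. The inequalities $\frac1r<\frac{d-1}{2(d+1)}$ and $\frac{2d+1}p+\frac1r<d$ imply
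$$\frac dp+\frac1r<\frac{2d^2+d-1}{2(2d+1)}<\frac d2,$$
so the stated exponents satisfy the hypotheses of the conjecture. They also have $2<p<4$. Proposition \ref{counter} with $q=p$ and $\alpha=\acr(p;p,r)$ requires
$$\frac{2d+1}p\le d-\frac{d-1}{2(d+1)},$$
which is false for these $p$.
\end{proof}

\end{document}
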